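# Absolutely continuous spectrum for random Schrödinger operators with arbitrarily slow power decay

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the lattice Schrödinger operator on $\mathbb Z^d$, $d\ge2$, with independent Gaussian potentials of size $|x|^{-\sigma}$. For every $0<\sigma<1/2$ and every coupling constant, we prove that the spectrum in $[-2d,2d]$ is almost surely purely absolutely continuous. Absolutely continuous spectrum was previously known only for $\sigma>1/2$. We also show that the localization length of the non-decaying Anderson model at weak disorder $\lambda$ exceeds every power of $1/\lambda$. In two dimensions the previous lower bound was $\lambda^{-2-1/13+o(1)}$.

## 1. Introduction

Let $d\ge2$, let $(\Delta f)_x=\sum_{|y-x|=1}f_y$, and write $\langle x\rangle=1+|x|$. Let $\xi_x$, $x\in\mathbb Z^d$, be independent standard Gaussians. Put
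$$m(z)=(\Delta-z)^{-1}_{00},\qquad \mathcal I=(-2d,2d)\setminus2\mathbb Z .$$
The free density of states is positive and real analytic on $\mathcal I$. Hence $m$ continues analytically from the upper half-plane across $\mathcal I$, and $\operatorname{Im}m>0$ there.

**Theorem 1.** Let $0<\sigma<1/2$. Suppose that $v_x\asymp\langle x\rangle^{-\sigma}$ and that $|v_x-v_y|\le C\langle x\rangle^{-\sigma-1}$ for $|x-y|=1$. Then, almost surely, $H=\Delta+v\xi$ has absolutely continuous spectrum $[-2d,2d]$, and its spectral measures have no singular part on this interval.

For example, one may take $v_x=\lambda\langle x\rangle^{-\sigma}$ with any $\lambda>0$. The spectrum outside the band is discrete, because the potential tends to zero.

**Theorem 2.** Let $H_\lambda=\Delta+\lambda\xi$. Fix a compact interval $I\subset\mathcal I$ and $N,D\ge2$. There is $c>0$ such that for all small $\lambda>0$, with probability at least $1-\lambda^D$,
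$$\big|(H_\lambda-E-i\lambda^N)^{-1}_{xx}-m(E)\big|\le\lambda^c\qquad\text{for all }E\in I,\ |x|\le\lambda^{-D}.$$
On this event every normalized eigenfunction with eigenvalue in $I$ satisfies $|\varphi(x)|^2\le C\lambda^N$ for $|x|\le\lambda^{-D}$.

The proofs do not cover the exponent $\sigma=1/2$ or non-Gaussian laws.

### Previous results

*Decaying potentials.* Bourgain [B1] proved absolute continuity on $\mathbb Z^2$ for $\sigma>1/2$; see Denisov [D] for the continuum. In $d=1$, slower decay gives pure point spectrum [Si]. For $d\ge5$, extended states of a renormalized operator were constructed for $\sigma>1/3$ in [B2] and for $\sigma>1/4$ in [LSZ], without determining the spectral type. Denisov and Kiselev [DK] pose the case of an exponent "even a little less than 1/2" as an open question. Theorem 1 answers it for the whole range $(0,1/2)$.

Chen [C] proved lower bounds on localization lengths in this range. He did not study the spectral type, but mentioned the suspicion that there is a significant point component. Theorem 1 excludes this inside the band.

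*Non-decaying potentials.* In $d=2$, Schlag, Shubin and Wolff [SSW] bounded the localization length below by $\lambda^{-2+o(1)}$. The best bound I know is $\lambda^{-2-1/13+o(1)}$, for most eigenfunctions, due to Black, Drogin and Hernández [BDH]. Fu [F] extended their method to block models. Much longer scales are known for random band matrices [DYYY, RBM], which have many random entries per row.

As reported in [JL2, RBM], two recent OpenAI preprints claim an interval of absolutely continuous spectrum for the weak-disorder Anderson model in $d\ge3$, and pure point spectrum in $d=2$. These claims concern non-decaying potentials and imply neither Theorem 1 nor the planar case of Theorem 2. We do not use them.

### Method

The approach of [C], which builds on [B1], is to resolve the potential into dyadic shells, and measure each shell by its variance against a damped resolvent. Relative to free motion, the shell $|x|\sim2^j$ costs $2^{(1-2\sigma)j}$. The divergence of this series is what limits [C] to finite times.

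We work with infinitesimal increments of the potential, with damping proportional to the variance not yet added. We measure each increment relative to the Dirichlet form with conductances $|G_{xy}|^2$, where $G$ is the current resolvent. The $j$-th shell then costs only $2^{-cj}$ (Step 6 below), and the series converges.

Flows that trade damping for noise come from random matrix theory [vSW, DY, YY], as does the equation for $|G_{xy}|^2$ [EKYY]. Fourth-power norms of the resolvent were used to control fluctuations in [BDH].

Throughout, $R$ is a large parameter and $\rho_x=R+|x|$. Functions are identified with multiplication operators.

## 2. A stability theorem for the resolvent flow

### 2.1 Statement

Let $\Lambda\subset\mathbb Z^d$ be finite and $s:\Lambda\to(0,1]$. Let $m\in\mathbb C$ have $\mu=\operatorname{Im}m>0$. Let $A$ be a complex symmetric matrix on $\Lambda$ with $\Gamma=-\operatorname{Im}A$ positive definite. For independent Brownian motions $B_x$ and $0\le t\le1$, put
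$$G=G(t)=\big(A+\sqrt s\,B(t)-\tau ms\big)^{-1},\qquad\tau=1-t,\qquad M=G(0).$$

In this section, $\|\cdot\|_q$ and $\langle\cdot,\cdot\rangle$ refer to the measure with weights $s_x$, and a kernel $K$ acts by $f\mapsto\sum_yK_{xy}s_yf_y$. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_{S_k}$ for Schatten norms. Test functions $f,g$ are real.

Let $\mathsf G,\mathsf T,\mathsf Q$ be the operators with kernels $G_{xy}$, $T_{xy}=|G_{xy}|^2$ and $G_{xy}^2$. Set
$$\psi_x=G_{x\,\cdot},\quad T_x=|\psi_x|^2,\quad Y_x=\|\psi_x\|_4^4,\quad a_x=G_{xx}-m,\quad b_x=\mu^{-1}\operatorname{Im}G_{xx}.$$
The Ward identity $\operatorname{Im}G=G^*(\Gamma+\tau\mu s)G$ gives $b=\tau\mathsf T1+\nu$, where $\nu_x=\mu^{-1}(G^*\Gamma G)_{xx}>0$. Thus $\mathsf L=b-\tau\mathsf T$ is positive definite, with form
$$\mathcal D(f)=\langle f,\mathsf Lf\rangle=\frac\tau2\sum_{x,y}s_xs_yT_{xy}(f_x-f_y)^2+\sum_xs_x\nu_xf_x^2 .$$
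Put $Z=\mathsf L^{-1}$ and
$$\mathcal D_w(f)=\tau\sum_ys_yT_{wy}(f_y-f_w)^2+\nu_wf_w^2,\qquad\text{so that}\quad\sum_ws_w\mathcal D_w\le2\mathcal D .$$
A superscript $0$ denotes the value at $t=0$.

**Proposition 3.** Let $0<\gamma\le1$ and $|m|,\mu^{-1}\le C_0$. Assume that, for all $x,y,f$:

- **(H1)** $|M_{xx}-m|+Y^0_x\le C_0\rho_x^{-\gamma}$ and $|M_{xy}|\le C_0\langle x-y\rangle^{-\gamma}$.
- **(H2)** $\|\mathsf Q^0\|\le1/16$.
- **(H3)** $|(\mathsf T^0f)_x|\le C_0\rho_x^{-\gamma}\mathcal D^0(f)^{1/2}$.
- **(H4)** $\sum_{x,y}s_xs_y\rho_x^\gamma|M_{xy}|^4(f_x-f_y)^2\le C_0\mathcal D^0(f)$.

For every $D$ there are $c>0$ and $R_0$, depending only on $d,\gamma,C_0,D$, such that for $R\ge R_0$,
$$\mathbb P\big(\max_x|G_{xx}(1)-m|\le R^{-c}\big)\ge1-R^{-D}.$$

The constants do not depend on $\Lambda$ or on a lower bound for $\Gamma$.

### 2.2 Identities

Itô's formula gives
$$dG_{xy}=\sum_wG_{xw}G_{wy}\,d\beta_w,\qquad d\beta_w=s_wa_w\,dt-\sqrt{s_w}\,dB_w.\tag{1}$$
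So $G_{xy}$ has drift $(\mathsf G(a\psi_x))_y$ and quadratic variation rate $(\mathsf TT_x)_y$.

Let $J:\mathbb C^\Lambda\to\mathbb C^\Lambda\oplus\mathbb C^\Lambda$ be the real matrix with blocks $(\tau\mu s)^{1/2}$ and $\Gamma^{1/2}$. The target space carries the unweighted Euclidean norm $|\cdot|$. A function on $\Lambda$ acts on the first summand and as zero on the second; a scalar acts on both.

Put $S=JGJ^T$ and $\mathbf v_w=JG\delta_w$. The matrix $S$ is symmetric, and its first diagonal block is unitarily equivalent to $\tau\mu\mathsf G$ through multiplication by $\sqrt s$. The Ward identity and the definitions give
$$SS^*=S^*S=\operatorname{Im}S,\quad\|S\|\le1,\quad\bar S\mathbf v_w=\operatorname{Im}\mathbf v_w,\quad S\delta_w=(\tau\mu s_w)^{1/2}\mathbf v_w,\tag{2}$$
$$|(f-f_w)\mathbf v_w|^2=\mu\mathcal D_w(f),\qquad\|[f,\bar S]\|_{S_2}^2=2\tau\mu^2\mathcal D(f).\tag{3}$$

Define
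$$\mathsf N_w=2\mu^{-1}\psi_w\operatorname{Im}\psi_w-2\tau\,\psi_w\bar{\mathsf G}\psi_w .$$
From (1) and the identity $\operatorname{Im}(\psi^2\beta)=\operatorname{Re}(2\beta\psi\operatorname{Im}\psi)+|\psi|^2\operatorname{Im}\beta$,
$$d\mathsf L=\big[\mathsf T-\tau\mathsf T^2+\operatorname{diag}(\mathsf T(b-1))\big]dt+\sum_w\operatorname{Re}(\mathsf N_w\,d\beta_w).$$
Expand $\mathsf L^2$ and use $\mathcal D_w(f)=b_wf_w^2-2\tau f_w(\mathsf Tf)_w+\tau(\mathsf Tf^2)_w$. The equation becomes
$$d\mathcal D(f)=\frac1\tau\Big[\mathcal D(f)-\|\mathsf Lf\|_2^2+\sum_ws_w(b_w-1)\mathcal D_w(f)\Big]dt+\operatorname{Re}\sum_w\langle f,\mathsf N_wf\rangle\,d\beta_w.\tag{4}$$

By (2), $\langle f,\mathsf N_wg\rangle=2(\tau\mu^2)^{-1}(g\mathbf v_w)^T[f,\bar S]\mathbf v_w$. The commutator is antisymmetric, so we may subtract a scalar from $g$:
$$\langle f,\mathsf N_wg\rangle=\frac2{\tau\mu^2}\big((g-g_w)\mathbf v_w\big)^T[f,\bar S]\mathbf v_w.\tag{5}$$
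By (2) and (3), $\sum_ws_w|[f,\bar S]\mathbf v_w|^2\le2\mu\mathcal D(f)$. Cauchy–Schwarz now gives
$$\sum_ws_w|\langle f,\mathsf N_wf\rangle|\le C\tau^{-1}\mathcal D(f).\tag{6}$$

We also need a variant of the noncommutative Burkholder inequality.

**Lemma 4.** Let $dX=X'dt+\sum_wN_w\,dB_w$ be a Hermitian matrix process with bounded coefficients, and let $k\ge2$. Suppose that $X(0)\le0$, that $\operatorname{tr}(X_+^{2k-1}X')\le0$, and that $\|\sum_wN_w^2\|_{S_k}\le\mathfrak v(t)$ with $\mathfrak v$ deterministic. Then for $h>0$,
$$\mathbb P\Big(\sup_{[0,t]}\lambda_{\max}(X)\ge h\Big)\le\Big(C_kh^{-2}\int_0^t\mathfrak v\Big)^k .$$

*Proof.* Let $\varphi(u)=u_+^{2k}$. In an eigenbasis of $X$ with eigenvalues $u_i$, the second derivative of $\operatorname{tr}\varphi$ in the direction $N$ is
$$\sum_{i,j}\frac{\varphi'(u_i)-\varphi'(u_j)}{u_i-u_j}|N_{ij}|^2\le\operatorname{tr}\big(\varphi''(X)N^2\big),$$
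since $\varphi''$ is convex. Stop when $\lambda_{\max}(X)$ reaches $h$. By Itô's formula and Hölder's inequality, $\Phi=\mathbb E\operatorname{tr}\varphi(X)$ satisfies $\Phi(t)\le C_k\int_0^t\mathfrak v\,\Phi^{1-1/k}$. Hence $\Phi(t)\le(C_k\int_0^t\mathfrak v)^k$. Apply Markov's inequality. ∎

### 2.3 The stopping time

Fix an integer $p\ge\max(2d,4D+4)/\gamma$, with conjugate exponent $p'$. Put
$$\phi_x=\rho_x^{-\gamma},\qquad\delta=R^{-\gamma/8},\qquad\omega_x=\tau/\rho_x .$$
Then $\|\phi\|_p+\|Y^0\|_p+\|a^0\|_{2p}\le C\delta^4$.

We will choose $\kappa\le1/(4p)$ in Step 1, then $\varepsilon\le\kappa/2$ in Step 2, and $R_0$ last. Set $\kappa'=\kappa^2/8$ and
$$\mathsf W=(1-\varepsilon)^{-1}+\tau^{1-\varepsilon}Z^0 .$$
Let $\theta$ be the first $t<1$ at which one of the following fails, with $\theta=1$ if none does.

- **(B1)** $\|T_x\|_{p'}<\tau^{-1}\omega_x^\kappa$ for all $x$.
- **(B2)** $Y_x<\tau^{-1}\omega_x^\kappa$ for all $x$.
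- **(B3)** $\|a\|_{2p}<\delta$.
- **(B4)** $|G_{xy}-M_{xy}|<\rho_x^{-\kappa/8}$ for all $x,y$.
- **(B5)** $\|\mathsf Q\|<\frac14\tau^{-1+\kappa'}$.
- **(B6)** $Z<(1+\varepsilon)\mathsf W$.

For large $R$ these hold at $t=0$; for (B1) this is part of Step 1. Call a probability *negligible* if it is $O(R^{-D-1})$. We show that each condition fails at a time $\theta<1$ only with negligible probability. Proposition 3 then follows from (B4), (H1) and continuity at $t=1$.

From now on all processes are stopped at $\theta$. The letter $k$ denotes a large integer, chosen separately in each step.

By (B4), $|G_{xy}|\le C$, $\|a\|_\infty\le CR^{-\kappa/8}$ and $1/2\le b\le2$. Thus $\mathsf T1\le2/\tau$ and $\mathsf L\le4$. The Schur test, (2) and interpolation give
$$\|\mathsf T\|_{q\to q}\le\frac2\tau\ \ (q\ge1),\qquad\|T_x\|_{p'}\le C\tau^{-1+1/p},\qquad\|\mathsf G\|_{2\to q}\le C\tau^{-1/2-1/q}\ \ (q\ge2).\tag{7}$$

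Let $F=\mathsf T(\phi+|a|^2)$. By (B3), $\|\phi+|a|^2\|_p\le2\delta^2$. Interpolating the first two bounds of (7) gives $\|\mathsf T\|_{p\to2p}\le C\tau^{-1+1/(2p)}$. Together with (B1), this yields
$$\|a\psi_x\|_2^2\le F_x\le\tau^{-1}\omega_x^\kappa,\qquad\|F\|_{2p}^2\le C\delta^4\tau^{-2+1/p}.\tag{8}$$

At time zero, insert $1=b^{-1}\mathsf L+b^{-1}\mathsf T$ and its adjoint on the two sides of $Z$. This gives $Z^0\le C+\mathsf K$, where $\mathsf K=2(b^{-1}\mathsf TZ\mathsf Tb^{-1})^0\ge0$. By duality, (H3) says that $\langle T^0_x,Z^0T^0_x\rangle\le C\phi_x^2$. So the kernel of $\mathsf K$ is bounded by $C\phi_x\phi_y$. By (B6),
$$Z\le C+2\tau^{1-\varepsilon}\mathsf K,\qquad\langle h,\mathsf Kh\rangle\le C\|\phi h\|_1^2,\qquad\mathcal D^0\le C\mathcal D .\tag{9}$$
The last bound follows from $Z\le C(1+Z^0)\le CZ^0$.

Finally, $1-\mathsf L\le Z-1$ and $|b-1|\le\varepsilon$. So (B6) also gives
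$$\tau\mathsf T\le5\varepsilon+2\tau^{1-\varepsilon}(C+\mathsf K).\tag{10}$$
The constants in (7)–(10) do not depend on $\kappa$ or $\varepsilon$.

### 2.4 Proof of Proposition 3

For $2<q\le4$, let $n=\|\psi_x\|_q^q$ and $\Theta=\langle|\psi_x|^{q-2},\mathsf TT_x\rangle$. By (1), the second-order Itô term in $dn$ is at most $C\Theta\,dt$. By Minkowski and Cauchy–Schwarz, the quadratic variation rate of $n$ is at most
$$C\big\langle|\psi_x|^{q-1},(\mathsf TT_x)^{1/2}\big\rangle^2\le Cn\Theta .$$
Using (7) for the first-order term, we obtain
$$\text{drift of }n^k\ \le\ C_kn^{k-1}\big(\Theta+n^{1-1/q}\tau^{-1/2-1/q}\|a\psi_x\|_2\big).\tag{11}$$

**Step 1: (B1).** Take $q=2p'$, so that $n=\|T_x\|_{p'}^{p'}$. Hölder's inequality, (7), (B3) and (H1) give
$$\Theta\le2n/\tau,\qquad\|a\psi_x\|_2\le n^{1/q},\qquad n(0)\le C\rho_x^{-\gamma/p}.$$
By (11), $\tau^{C'_k}n^k$ is a supermartingale for a suitable $C'_k$. Apply the maximal inequality with $k$ large and sum over $x$. Outside an event of negligible probability,
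$$n\le\tau^{-C_1}\rho_x^{-\gamma/(2p)}\qquad\text{for all }x\text{ and }t\le\theta,$$
where $C_1$ does not depend on $\kappa$ or $\varepsilon$.

We also have $n\le C/\tau$, and $1/p'<1$. Take a geometric mean of the two bounds on $n$, with small weight on the first. This gives $\|T_x\|_{p'}\le C\tau^{-1}\omega_x^{2\kappa}$ for some $\kappa\in(0,1/(4p)]$, which we now fix. Since $\omega_x\le1/R$, this is strictly stronger than (B1).

**Step 2: (B2).** Take $q=4$. By (9) and (10),
$$\Theta\le(5\varepsilon/\tau+C\tau^{-\varepsilon})Y_x+C\tau^{-\varepsilon}F_x^2 .$$
Young's inequality gives $(Y_x/\tau)^{3/4}F_x^{1/2}\le\varepsilon Y_x/\tau+\varepsilon^{-3}F_x^2$. Hence
$$\text{drift of }Y_x^k\ \le\ C_kY_x^{k-1}\big[(\varepsilon/\tau+\tau^{-\varepsilon})Y_x+\varepsilon^{-3}\tau^{-\varepsilon}F_x^2\big],\tag{12}$$
with $C_k$ independent of $\varepsilon$. Fix $k\ge(d+D+1)/\kappa$. Then fix $\varepsilon\le\kappa/2$ with $\varepsilon\max(C_k,C_p)\le1/2$.

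Let $\hat Y=\tau^{1-\kappa}\rho_x^{2\kappa}Y_x$, so that $\hat Y(0)\le C$. In the drift of $\hat Y^k$, the derivative of the prefactor absorbs the term containing $\varepsilon/\tau$. By (8), what remains is at most $C\tau^{-1+\kappa/2}(1+\hat Y^k)$.

This rate is integrable on $[0,1]$. Therefore $\mathbb P(\sup\hat Y\ge\rho_x^\kappa)\le C\rho_x^{-k\kappa}$, and the sum over $x$ is negligible.

**Step 3: (B3).** Use (12) with $k=p$ and sum over $x$ with weights $s_x$. By Hölder's inequality and the second part of (8), the quantity $\Psi=\|\delta^{-4}\tau^{1-\kappa}Y\|_p^p$ has drift at most $C\tau^{-1+\kappa/2}(1+\Psi)$. Since $\Psi(0)\le C$, we get $\mathbb E\Psi(t\wedge\theta)\le C$.

By (1), $da=\mathsf Qa\,dt+d\mathfrak m$, where the martingale $\mathfrak m_x$ has quadratic variation rate $Y_x$. The Burkholder–Davis–Gundy and Minkowski inequalities give
$$\mathbb E\sup\|\mathfrak m\|_{2p}^{2p}\le C\,\mathbb E\Big\|\int_0^\theta Y\,dt\Big\|_p^p\le C\delta^{4p}.$$
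Interpolate (B5) with $\|\mathsf Q\|_{\infty\to\infty}\le2/\tau$. This gives $\|\mathsf Q\|_{2p\to2p}\le C\tau^{-1+\kappa'/p}$, which is integrable. By Gronwall's inequality,
$$\sup\|a\|_{2p}\le C\big(\delta^4+\sup\|\mathfrak m\|_{2p}\big).$$
This reaches $\delta$ with probability at most $C\delta^{2p}$, which is negligible.

**Step 4: (B4).** By (7) and (8), the drift of $G_{xy}$ has modulus at most $C\tau^{-1}\omega_x^{\kappa/2}$. Its time integral is at most $C\rho_x^{-\kappa/2}$. By (B2), the total quadratic variation is at most
$$\int_0^\theta(Y_xY_y)^{1/2}dt\le C(\rho_x\rho_y)^{-\kappa/2}.$$
The exponential martingale inequality bounds the failure probability by $4\exp(-c\rho_x^{\kappa/4}\rho_y^{\kappa/2})$. The sum over $x,y$ is negligible.

**Step 5: (B5).** By (2), (7) and (B2),
$$\|\psi_wS\|^2\le\|\psi_w(\operatorname{Im}S)\bar\psi_w\|_{S_2}\le\tau\mu\langle T_w,\mathsf TT_w\rangle^{1/2}\le C\omega_w^{\kappa/2}.\tag{13}$$
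The same bound holds for $S\psi_w$ and $\psi_w\bar S$. Equation (1) gives
$$d\mathsf Q=(\mathsf Q^2+\mathsf E)\,dt+\sum_wN_w\,dB_w,\qquad N_w=-2\sqrt{s_w}\,\psi_w\mathsf G\psi_w ,$$
where $\mathsf E$ has the symmetric kernel $2G_{xy}(\mathsf G(a\psi_x))_y$. The Schur test, (7) and (8) give $\|\mathsf E\|\le CR^{-\kappa/2}\tau^{-2+\kappa/2}$.

By (13), both $\sum N_wN_w^*$ and $\sum N_w^*N_w$ are at most $C\tau^{-2}\operatorname{diag}(\mathsf T\omega^{\kappa/2})$. Since $\omega\le\phi$, Hölder's inequality gives
$$(\mathsf T\omega^{\kappa/2})_x\le(2/\tau)^{1-\kappa/2}F_x^{\kappa/2}\le2\tau^{-1}\omega_x^{4\kappa'}.$$
For large $k$, both sums therefore have $S_k$ norm at most $CR^{-2\kappa'}\tau^{-3+4\kappa'}$.

Let $\mathcal M$ be the martingale part of $\mathsf Q$. Apply Lemma 4 to $\begin{pmatrix}0&\mathcal M\\\mathcal M^*&0\end{pmatrix}$ on $[0,1-2^{-j}]$, with $h=2^{j(1-\kappa')}/64$. The exceptional probabilities are at most $(CR^{-2\kappa'}2^{-2j\kappa'})^k$, and their sum over $j\ge1$ is negligible.

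Outside these events, $\|\mathcal M\|\le\tau^{-1+\kappa'}/32$ for all $t\le\theta$. Integrating the equation for $\mathsf Q$ and using (H2) and (B5),
$$\|\mathsf Q\|\le\Big(\frac1{16}+\frac18+CR^{-\kappa/2}+\frac1{32}\Big)\tau^{-1+\kappa'}<\frac14\tau^{-1+\kappa'}.$$

**Step 6: (B6).** Define the relative noise and its variance in each dyadic shell by
$$\tilde N_w=\sqrt{s_w}\,Z^{1/2}(\operatorname{Re}\mathsf N_w)Z^{1/2},\qquad\mathsf V_j=\sum_{2^j\le\rho_w<2^{j+1}}\tilde N_w^2,\qquad\mathsf V=\sum_j\mathsf V_j .$$

*Operator norm of a shell.* Fix $g$. Put $h=(\operatorname{Re}\mathsf N_w)g$ and $\mathbf u=(g-g_w)\mathbf v_w$. Then $\|\tilde N_w\mathsf L^{1/2}g\|_2^2=s_w\langle h,Zh\rangle$. Reading off the coefficient of $f_x$ in (5) gives
$$|h_x|\le C(\tau s_x)^{-1/2}|G_{xw}|\big(|\mathbf u(x)|+|(\bar S\mathbf u)(x)|\big).$$
By (3), (8) and (13),
$$\|\phi h\|_1^2\le C\tau^{-2}\omega_w^\kappa\mathcal D_w(g),$$
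$$\|h\|_2^2\le C\tau^{-1}\omega_w^{\kappa/2}\mathcal D_w(g)+C\sum_xs_xT_{xw}^2(g_x-g_w)^2 .$$
By (B4), $T_{xw}^2\le16|M_{xw}|^4+4\rho_w^{-\kappa/4}T_{xw}$. Insert these bounds into (9) and sum over the shell. For the terms containing $|M|^4$, use (H4) and $\mathcal D^0\le C\mathcal D$. The result is
$$\|\mathsf V_j\|\le C\tau^{-1}2^{-j\kappa/4}.\tag{14}$$

*Schatten norm of a shell.* We can write $\operatorname{Re}\mathsf N_w=|\psi_w|O_w|\psi_w|$ with $\|O_w\|\le C$. Fix $l>4d/\kappa$. By (H1) and (B4), $\sum_xT_{xw}^l\le C$. Also $\operatorname{tr}(|\psi_w|\mathsf K|\psi_w|)\le CF_w$. So (8) and (9) give
$$\|\tilde N_w\|_{S_l}\le C\big\||\psi_w|Z|\psi_w|\big\|_{S_l}\le C+C\tau^{1-\varepsilon}F_w\le C .$$
Hence $\|\mathsf V_j\|_{S_l}\le C2^{jd}$. For large $k$, interpolation with (14) gives $\|\mathsf V_j\|_{S_k}\le C\tau^{-1+l/k}2^{-j\kappa/8}$. Summing over the shells,
$$\|\mathsf V\|_{S_k}\le CR^{-\kappa/8}\tau^{-1+l/k}.\tag{15}$$

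*Comparison with $\mathsf W$.* By (4) and (6), the drift of $\mathsf L$ is $\tau^{-1}(\mathsf L-\mathsf L^2)+\mathsf E'$, where $\pm\mathsf E'\le C\|a\|_\infty\tau^{-1}\mathsf L$. So $Z$ has noise coefficients $Z^{1/2}\tilde N_wZ^{1/2}$. For large $R$ its drift satisfies
$$\tau^{-1}(1-Z)-Z\mathsf E'Z+Z^{1/2}\mathsf VZ^{1/2}\le\tau^{-1}\big(1-(1-\varepsilon)Z\big).$$

The commuting family $\mathsf W$ solves $\dot{\mathsf W}=\tau^{-1}(1-(1-\varepsilon)\mathsf W)$. Put
$$\Omega=-\dot{\mathsf W}\mathsf W^{-1}\le(1-\varepsilon)/\tau,\qquad X=\mathsf W^{-1/2}(Z-\mathsf W)\mathsf W^{-1/2}.$$
Then $X(0)\le0$, and the drift of $X$ satisfies $X'\le\frac12(\Omega X+X\Omega)-(1-\varepsilon)X/\tau$. Consequently
$$\operatorname{tr}(X_+^{2k-1}X')\le\operatorname{tr}\big(X_+^{2k}(\Omega-(1-\varepsilon)/\tau)\big)\le0 .$$

The noise coefficients of $X$ are $U\tilde N_wU^*$, where $U=\mathsf W^{-1/2}Z^{1/2}$ and $\|U\|^2\le2$. The sum of their squares has $S_k$ norm at most $4\|\mathsf V\|_{S_k}$. By Lemma 4 and (15), $\lambda_{\max}(X)$ reaches $\varepsilon$ with probability at most $CR^{-k\kappa/8}$. This is negligible for large $k$, and Proposition 3 is proved. ∎

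## 3. The initial estimates

This section is deterministic, and its $\ell^2$ norms are unweighted. We verify (H1)–(H4) for the lattice Laplacian.

### 3.1 The free resolvent

Let $e(k)=2\sum_j\cos k_j$ on the torus $\mathbb T^d$ with normalized measure. For $E\in\mathcal I$, the set $\Sigma_E=\{e=E\}$ is a compact analytic hypersurface.

**Lemma 5.** Let $E\in\mathcal I$. If $q\in\mathbb T^d\setminus\{0\}$, the set $\{k\in\Sigma_E:e(k+q)=E\}$ has zero area. For a unit vector $\mathbf n$, the function $\mathbf n\cdot\nabla e$ does not vanish on an open piece of $\Sigma_E$. In particular, no open piece lies in a hyperplane.

*Proof.* The Laurent polynomial $P=\sum_j(z_j+z_j^{-1})-E$ is irreducible. Indeed, $z_1P$ is a monic quadratic in $z_1$. Its discriminant is not a square, because setting $z_3=\dots=z_d=i$ gives $(z_2+z_2^{-1}-E)^2-4$, which has simple zeros.

Let $P_q$ be the Laurent polynomial of $e(\cdot+q)-E$. If the first claim fails, then by analyticity $P_q$ vanishes on an open piece of $\Sigma_E$. We may take this piece to be a graph over $d-1$ of the coordinates. The resultant of $P$ and $P_q$ in the remaining variable vanishes on an open subset of $\mathbb T^{d-1}$, hence identically. So $P$ divides $P_q$.

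Comparing degrees gives $P_q=cP$. Since $E\neq0$, we get $c=1$ and then $q=0$, a contradiction. If the second claim failed, a small $q$ parallel to $\mathbf n$ would contradict the first. ∎

**Lemma 6.** Let $\operatorname{Re}\zeta$ range over a compact subset of $\mathcal I$, and let $\eta=\operatorname{Im}\zeta>0$ be small. Put $r_\zeta=(\Delta-\zeta)^{-1}\delta_0$ and $\pi_\zeta=|r_\zeta|^2/\|r_\zeta\|^2$. Uniformly in $\zeta$:

1. $\eta\|r_\zeta\|^2\asymp1$ and $\sum_xe^{c\eta|x|}\pi_\zeta(x)\le C$.
2. $|r_\zeta(x)|\le C\langle x\rangle^{-c}$.
3. $\hat\pi_\zeta(q)\le1-c$ for $|q|\ge\eta$.
4. Convolution by $\eta r_\zeta^2$ has $\ell^2$ operator norm $o(1)$ as $\eta\to0$.

*Proof.* (1) We have $\eta\|r_\zeta\|^2=\operatorname{Im}m(\zeta)$. Shifting one coordinate of $k$ by $\pm ic\eta$ changes $e$ by at most $\eta/2$, so it at most doubles $|e-\zeta|^{-1}$. Apply Plancherel.

(2) Take $\chi\in C_c^\infty(\mathcal I)$ equal to $1$ near the given compact set. Then
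$$r_\zeta(x)=\int\frac{\chi(u)\hat\sigma_u(x)}{u-\zeta}\,du+O(\langle x\rangle^{-1}),$$
where $\sigma_u$ is the coarea measure on $\Sigma_u$.

By Lemma 5 and analyticity, $\Sigma_u$ has finite type. Smooth measures on such surfaces have power Fourier decay [St, Ch. VIII, §3.2]. That estimate depends only on bounds for finitely many derivatives, so $|\hat\sigma_u(x)|\le C\langle x\rangle^{-c}$ uniformly on $\operatorname{supp}\chi$.

Also $|\partial_u\hat\sigma_u(x)|\le C\langle x\rangle$. So a Hölder norm of small exponent of $u\mapsto\chi(u)\hat\sigma_u(x)$ is $O(\langle x\rangle^{-c/2})$. This norm bounds the Cauchy integral.

(3) By Plancherel,
$$2\|r_\zeta\|^2\big(1-\hat\pi_\zeta(q)\big)=\int\frac{|e(k+q)-e(k)|^2}{|e(k)-\zeta|^2\,|e(k+q)-\zeta|^2}\,dk .$$
The functions $(e(\cdot+q)-e)/|q|$ are uniformly Lipschitz, and their limits as $q\to0$ have the form $\mathbf n\cdot\nabla e$. By Lemma 5 and compactness, each has modulus at least $c$ on some ball of radius $c$ centered on $\Sigma_{\operatorname{Re}\zeta}$.

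The part of this ball where $|e-\operatorname{Re}\zeta|\le\eta$ has measure at least $c\eta$. If $|q|\ge\eta$, the integrand is at least $c\eta^{-2}$ there.

(4) The Fourier multiplier is
$$\eta\int(e(k)-\zeta)^{-1}(e(k+q)-\zeta)^{-1}dk.$$
It suffices to show that it tends to zero along sequences with $\zeta\to E$ and $q\to q_0$.

Suppose $q_0\ne0$, and let $O$ be a neighborhood of $\{e=e(\cdot+q_0)=E\}$. Outside $O$ one of the two factors is bounded, so the contribution is $O(\eta|\log\eta|)$. By Cauchy–Schwarz, the contribution of $O$ has upper limit at most $C\operatorname{area}(\bar O\cap\Sigma_E)^{1/2}$. This is arbitrarily small by Lemma 5.

Suppose $q_0=0$. The integral equals $\int_0^1\int(e_u-\zeta)^{-2}dk\,du$, where $e_u=(1-u)e+u\,e(\cdot+q)$. It is bounded, because the densities of states of the $e_u$ are uniformly smooth near $E$. ∎

### 3.2 Slowly varying damping

Fix $0<\sigma<1/2$ and a compact interval $I\subset\mathcal I$. Assume that $s:\mathbb Z^d\to(0,\infty)$ satisfies
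$$C_*^{-1}\le s_x\rho_x^{2\sigma}\le C_*,\qquad|s_x-s_y|\le C_*s_x/\rho_x\quad\text{for }|x-y|=1.\tag{16}$$
Let $E\in I$, $m=m(E)$, $L\ge R$ and $\Lambda=\{|x|\le L\}$. Define
$$\zeta_x=E+iL^{-2}+ms_x,\qquad\eta_x=\operatorname{Im}\zeta_x,\qquad M=(\Delta-\zeta)^{-1}\ \text{ on }\ell^2(\mathbb Z^d).$$
We have $\eta_x\ge c\rho_x^{-2\sigma}$ everywhere, and $\eta_x=\mu s_x(1+O(1/R))$ for $|x|\le3L$.

Let $A$ be the Schur complement onto $\Lambda$ of $\Delta-E-iL^{-2}-ms1_{\Lambda^c}$. It is symmetric, $-\operatorname{Im}A\ge L^{-2}$, and $(A-ms)^{-1}$ is the restriction of $M$ to $\Lambda$. So we are in the setting of Section 2.

**Proposition 7.** For large $R$, (H1)–(H4) hold. The constants $\gamma,C_0$ and the threshold for $R$ depend only on $d,\sigma,C_*,I$.

Put $\alpha=1/2-\sigma>0$. The Ward identity gives
$$\sum_y\eta_y|M_{xy}|^2=\operatorname{Im}M_{xx},\qquad\|\eta^{1/2}M\eta^{1/2}\|\le1.\tag{17}$$

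**Lemma 8.** Let $o,x\in\mathbb Z^d$ with $|x-o|\le\rho_o^{1-\alpha}$, and put $r=r_{\zeta_o}(\cdot-x)$. Then
$$\|\eta^{1/2}M\delta_x-\eta_o^{1/2}r\|+\|M\delta_x-r\|_\infty\le C\rho_o^{-\alpha}.$$

*Proof.* We have $M\delta_x-r=M(\zeta-\zeta_o)r$ and $|\zeta-\zeta_o|\le C|\eta-\eta_o|$. We claim that
$$\|\eta^{-1/2}(\eta-\eta_o)r\|\le C\rho_o^{-\alpha}.$$
For $|y-x|\le\rho_o^{1-\alpha}$, (16) gives $|\eta_y/\eta_o-1|\le C\rho_o^{-\alpha}$. For the remaining $y$, use $(\eta_y/\eta_o)^{\pm1}\le C\langle y-o\rangle$, Lemma 6(1), and $\eta_o\rho_o^{1-\alpha}\ge c\rho_o^\alpha$. This proves the claim.

The first estimate follows from the claim, (17), and $|\eta^{1/2}-\eta_o^{1/2}|\le\eta^{-1/2}|\eta-\eta_o|$. It implies $\|\eta^{1/2}M\delta_y\|\le C$ for every $y$. Cauchy–Schwarz in the resolvent identity then gives the second estimate. ∎

**Lemma 9.** Extend $f:\Lambda\to\mathbb R$ by zero. There is $h:\mathbb Z^d\to[0,\infty)$ such that
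$$|f_x-f_y|\le h_x+h_y\quad\text{if }|x-y|\le\frac1{2\eta_x},$$
$$\sum_x\eta_x\rho_x^{-\epsilon}h_x^2\le C_\epsilon\mathcal D^0(f)\quad\text{for every }\epsilon>0.\tag{18}$$

*Proof.* The Markov kernel $P(x,y)=|M_{xy}|^2\eta_y/\operatorname{Im}M_{xx}$ on $\mathbb Z^d$ is reversible for the weights $\eta_x\operatorname{Im}M_{xx}\asymp\eta_x$. Its Dirichlet form at $f$ is at most $C\mathcal D^0(f)$. Indeed, $\eta\le Cs$ on $\Lambda$, and (17) gives $\sum_{y\notin\Lambda}\eta_y|M_{xy}|^2\le\mu\nu_x^0$ for $x\in\Lambda$.

Let $\Pi=(1+P)/2$ and $\mathcal E_n(x)=\sum_y\Pi^n(x,y)(f_x-f_y)^2$. Since $1-\Pi^n\le n(1-\Pi)$,
$$\sum_x\eta_x\mathcal E_n(x)\le Cn\mathcal D^0(f).\tag{19}$$

Fix $x$ with $2^j\le\rho_x<2^{j+1}$. Put $n=j^2$ and $\pi=(\delta_0+\pi_{\zeta_x})/2$, so that $\hat\pi\ge0$. By Lemma 6, $\hat\pi(q)^n\ge1/2$ for $|q|\le c\eta_x/n$, and $\hat\pi(q)^n\le e^{-cj^2}$ for $|q|\ge\eta_x$. If $|u|\le1/\eta_x$ and $|q|\le\eta_x$, then $\cos(q\cdot u)\ge1/2$. Fourier inversion therefore gives
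$$\pi^{*n}(u)\ge c(\eta_x/n)^d\qquad\text{for }|u|\le1/\eta_x .$$
So for $|y-x|\le1/(2\eta_x)$, the laws of the $n$-step $\pi$-walks from $x$ and from $y$ have common mass at least $cn^{-d}$.

By Lemma 6(1), these walks stay within distance $\rho_x^{1-\alpha}$ of $x$, except with probability $Cn\exp(-c\rho_x^\alpha/n)$. By Lemma 8, inside that ball one step of $\Pi$ differs from one step of the $\pi$-walk by $O(\rho_x^{-\alpha})$ in total variation. Since $n\rho_x^{-\alpha}\ll n^{-d}$, the laws $\Pi^n(x,\cdot)$ and $\Pi^n(y,\cdot)$ also have common mass at least $cn^{-d}$. Hence
$$(f_x-f_y)^2\le Cn^d\big(\mathcal E_n(x)+\mathcal E_n(y)\big).$$
For $x$ in the $j$-th shell, set $h_x^2=C\sum_{|i-j|\le1}i^{2d}\mathcal E_{i^2}(x)$. This gives the first claim. Summing (19) over the shells gives (18). ∎

### 3.3 Proof of Proposition 7

We decrease $\gamma$ as needed.

**(H1).** Lemma 8 with $o=x$ gives $|M_{xx}-m|\le C(\rho_x^{-\alpha}+s_x)$ on $\Lambda$. For the off-diagonal bound, assume by symmetry that $\rho_x\ge\rho_y$. Then $\langle x-y\rangle\le2\rho_x$, and Lemmas 6(2) and 8 give $|M_{xy}|\le C\langle x-y\rangle^{-c}$.

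For sufficiently small $\epsilon\ge0$ we also have
$$\sum_{y\in\Lambda}s_y\rho_y^\epsilon|M_{xy}|^4\le C\rho_x^{-c}.\tag{20}$$
Indeed, the terms with $|x-y|\le\rho_x^{\sigma/d}$ contribute $O(\rho_x^{\epsilon-\sigma})$. For the other terms, $\rho_y\le\rho_x\langle x-y\rangle$ gives $\rho_y^\epsilon|M_{xy}|^2\le C\rho_x^{-c}$, and (17) applies. The case $\epsilon=0$ bounds $Y_x^0$.

**(H2).** Cover $\Lambda$ by balls with centers $o_i\in\Lambda$ and radii $\rho_{o_i}^{1-\alpha}$, whose doubles $O_i$ have bounded overlap. Assign each $x\in\Lambda$ to one ball containing it. For $x$ assigned to the $i$-th ball, write
$$s_yM_{xy}^2=\mu^{-1}\eta_{o_i}\,r_{\zeta_{o_i}}(y-x)^2\,1_{O_i}(y)+\mathcal R_{xy}.$$
The first term defines an operator of norm $o(1)$ on $\ell^2(s)$ as $R\to\infty$. This follows from Lemma 6(4), bounded overlap, and $s\asymp s_{o_i}$ on $O_i$.

Lemmas 6(1) and 8 give $\sum_y|\mathcal R_{xy}|\le CR^{-\alpha}$. Also $\sum_xs_x|\mathcal R_{xy}|\le Cs_y$, since each of the other two kernels satisfies this bound. By the Schur test, $\mathcal R$ has norm $O(R^{-\alpha/2})$ on $\ell^2(s)$.

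**(H3).** Let $\bar f_x$ be the average of $f$ with weights proportional to $(1-4\eta_x|x-y|)_+$. The normalized weights are $O(\eta_x^d)$, and they change by $O(\eta_x^{d+1})$ when $x$ moves to a neighbor. By Lemma 9,
$$|f_x-\bar f_x|+\eta_x^{-1}|\nabla\bar f(x)|\le C\bar h_x,\qquad\bar h_x^2=h_x^2+\eta_x^d\sum_{|y-x|\le1/(2\eta_x)}h_y^2 .$$
The function $\bar h$ also satisfies (18). Since $\bar f$ is supported in $|x|\le3L$, where $\eta\asymp\rho^{-2\sigma}$, we get
$$\sum_x\rho_x^\sigma|\nabla\bar f(x)|^2\le C\mathcal D^0(f).$$

The fundamental solution of the lattice Laplace equation has gradient $O(\langle x\rangle^{1-d})$ [LL, Ch. 4]. Summation by parts and Cauchy–Schwarz give
$$|\bar f_x|^2\le C\mathcal D^0(f)\sum_y\langle x-y\rangle^{2-2d}\rho_y^{-\sigma}\le C\rho_x^{-\sigma/2}\mathcal D^0(f).$$
Here we used $d\ge2$ and $\sigma>0$.

By Lemmas 6(1) and 8, the sum of $s_y|M_{xy}|^2$ over $|y-x|>\rho_x/2$ is $O(\rho_x^{-2\alpha})$. Hence $|(\mathsf T^0\bar f)_x|\le C\rho_x^{-c}\mathcal D^0(f)^{1/2}$. The same bound for $f-\bar f$ follows from Cauchy–Schwarz, (20), and (18) for $\bar h$.

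**(H4).** If $|x-y|>\rho_x^{\sigma/d}$, then $\rho_x^\gamma|M_{xy}|^2\le C$ for small $\gamma$. So these pairs contribute at most $C\mathcal D^0(f)$. By Lemma 9, for $\gamma\le\sigma/2$ the other pairs contribute at most
$$C\sum_{x\in\Lambda}s_x^2\rho_x^{\gamma+\sigma}h_x^2\le C\sum_x\eta_x\rho_x^{-\sigma/2}h_x^2\le C\mathcal D^0(f).\qquad∎$$

## 4. Proofs of the theorems

For $s$ satisfying (16), define
$$\mathcal G_L(z)=\big(\Delta+\sqrt s\,\xi1_\Lambda-m(z)s1_{\Lambda^c}-z-iL^{-2}\big)^{-1}_{00}.$$
This function is analytic in the upper half-plane, has nonnegative imaginary part, and is continuous up to $I$. For $E\in I$ it has the law of $G_{00}(1)$. Let
$$\mathcal B=\{E\in I:|\mathcal G_L(E)-m(E)|>R^{-c}\}.$$
Propositions 3 and 7 give
$$\mathbb P(E\in\mathcal B)\le R^{-D}\qquad\text{for all }E\in I,\ L\ge R\ge R_0.\tag{21}$$

The analytic function $\Phi_L=(\mathcal G_L+i)^{-1}-(m+i)^{-1}$ is bounded by $2$. Writing $P_z$ for the Poisson kernel, we get
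$$|\Phi_L(z)|\le R^{-c}+2\int_{\mathcal B\cup I^c}P_z(E)\,dE.\tag{22}$$

### Proof of Theorem 1

Take $s_x=\min(v_x^2,R^{-2\sigma})$. This satisfies (16) with $C_*$ independent of $R$. The operator $H^R=\Delta+\sqrt s\,\xi$ differs from $H$ by a finite-rank operator. Let $\mathcal G^R$ and $\mathcal G$ be the $00$ entries of the resolvents of $H^R$ and $H$.

Almost surely $\sqrt{s_x}\,\xi_x\to0$. So $\mathcal G_L(z)\to\mathcal G^R(z)$ as $L\to\infty$, for $\operatorname{Im}z>0$. Take expectations in (22), let $L\to\infty$, and then let $\operatorname{Im}z\downarrow0$. For almost every $E\in I$,
$$\mathbb E\big|(\mathcal G^R(E+i0)+i)^{-1}-(m(E)+i)^{-1}\big|\le R^{-c}+2R^{-D}.$$
Since $\operatorname{Im}m$ is bounded below on $I$, it follows that
$$\mathbb E\,\big|\{E\in I:\operatorname{Im}\mathcal G^R(E+i0)=0\}\big|\longrightarrow0\qquad(R\to\infty).\tag{23}$$

We use a theorem of Jakšić and Last [JL1]. For a lattice Schrödinger operator whose potentials are independent with absolutely continuous laws, the spectral measure $\varrho$ of $\delta_0$ almost surely has the same null sets as the projection-valued spectral measure.

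By the Kato–Rosenblum theorem, the absolutely continuous parts of $H$ and $H^R$ are unitarily equivalent. Hence, almost surely and up to Lebesgue null sets,
$$\{E:\operatorname{Im}\mathcal G^R(E+i0)>0\}\subset\{E:\operatorname{Im}\mathcal G(E+i0)>0\}.$$
Apply (23) to countably many intervals covering $\mathcal I$. Almost surely, $\operatorname{Im}\mathcal G(E+i0)>0$ for almost every $E\in[-2d,2d]$. Since the essential spectrum is $[-2d,2d]$, this identifies the absolutely continuous spectrum.

To exclude a singular part, write $\mathcal G(z)=(v_0\xi_0-w(z))^{-1}$, where the Herglotz function $w$ does not depend on $\xi_0$. Let $\mathcal N$ be the set of $E\in[-2d,2d]$ at which $w(E+i0)$ does not exist as a point of the open upper half-plane.

This set is almost surely Lebesgue null, and it does not depend on $\xi_0$. It carries the singular part of $\varrho$ on $[-2d,2d]$, because $\mathcal G(E+i0)$ is finite outside it. Spectral averaging gives
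$$\int_{\mathbb R}\varrho(\mathcal N)\,d\xi_0=|\mathcal N|/v_0=0 .$$
So $\varrho$ almost surely has no singular part on $[-2d,2d]$. By [JL1], neither does any other spectral measure of $H$. ∎

### Proof of Theorem 2

Take
$$\sigma=\frac1{2N},\qquad\eta=\lambda^N,\qquad L=R=\eta^{-2},\qquad s_x=\max(R,|x|)^{-2\sigma}.$$
Then (16) holds, and $s=\lambda^2$ on $\Lambda$.

Apply (21) on a slightly larger interval containing $I$ in its interior, with an exponent $D'$. With probability at least $1-CR^{1-D'}$ we have $|\mathcal B|\le\eta^2$. On this event, (22) gives
$$|\mathcal G_L(E+i\eta)-m(E)|\le C(R^{-c}+\eta)\qquad\text{for all }E\in I.$$

The operator defining $\mathcal G_L$ and the operator $H_\lambda$ have the same restriction to $\Lambda$. Use the geometric resolvent identity and the Combes–Thomas bound for this restriction. At the spectral parameter $E+i\eta+iL^{-2}$, the two $00$ resolvent entries differ by at most $CL^d\eta^{-2}e^{-c\eta L}$. Removing the shift $iL^{-2}$ costs at most $L^{-2}\eta^{-2}=\eta^2$.

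This proves the resolvent estimate at $x=0$. Translation invariance and a union bound, with $D'$ large, give it for all $|x|\le\lambda^{-D}$.

Finally, if $H_\lambda\varphi=E\varphi$ with $E\in I$ and $\|\varphi\|=1$, then
$$|\varphi(x)|^2\le\eta\operatorname{Im}(H_\lambda-E-i\eta)^{-1}_{xx}\le C\lambda^N.\qquad∎$$
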